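\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\def\cl{\mathcal{L}}
\def\cw{\mathcal{W}}
\def\ck{\mathcal{K}}
\def\eps{\varepsilon}
\def\wh{\widehat}

\begin{document}

\title{On the Wandering Intervals of Lorenz Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct non-flat contracting Lorenz maps with negative Schwarzian derivative that have a wandering interval and are not Cherry maps. This disproves a conjecture of Martens and de Melo. Examples exist for all critical exponents bigger than one, and already in the quadratic Lorenz family. Their attractor can be prescribed to be a solenoid, a chaotic Cantor set or a wild Cantor set, so every case of Brand\~ao's classification of topological attractors occurs. Examples of each kind approximate in the $C^1$ topology every finitely renormalizable map of this class that has no periodic or Cherry attractor.
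\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The geometric models of Afraimovich, Bykov and Shil'nikov \cite{ABS} and of Guckenheimer and Williams \cite{GW} reduce flows like the one found by Lorenz \cite{Lor} to an interval map with two increasing branches. If the weak stable eigenvalue of the singularity dominates the unstable one, as in the works of Arneodo, Coullet and Tresser \cite{ACT} and of Rovella \cite{Rov}, the derivative of this map vanishes at the discontinuity. One then speaks of a contracting Lorenz map.

Brand\~ao \cite{B1,B2} showed that such a map, if it has no periodic attractor, has a single topological attractor, and he listed its possible types. Two entries of the list in \cite{B1}, the chaotic Cantor set and the wild Cantor set, require a wandering interval. Whether they occur was left open.

\subsection{Wandering intervals of one dimensional Lorenz maps}

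Smooth interval maps with non-flat critical points have no wandering intervals \cite{Gu,MMS}. A Lorenz map can have one for an elementary reason: a return map may be an injective, non-surjective circle map with irrational rotation number, and then the interval missing from its image wanders. This is the Cherry case. Martens and de Melo conjectured in 1996 that it is the only one \cite[Conjecture 1.14]{MM}. That would remove both entries from the list. We prove that the conjecture is false and that no entry can be removed.

Here is the mechanism, in informal terms. Put the discontinuity at $0$. Suppose that $0_+$ is periodic, with return map $G(x)\approx x^\beta$ and immediate basin $(0,q)$, and that the orbit of $0_-$ falls on $q$. Perturb the map so that $G(0_+)=-\eps$. Points of the old basin now slide towards $0$, cross to its left side, follow $0_-$ to a neighborhood of $q$, and slide down again. Along this trip, contraction and expansion almost cancel. If we arrange that $-\eps$ comes back exactly to $0$, we get a new periodic attractor. In the scale $\log\log(1/x)$, its immediate basin contains almost a whole fundamental domain of the old one. So an interval shorter than a fundamental domain can pass from the old basin to the new one without being cut. After infinitely many such steps no periodic attractor is left, but the interval is still there.

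\section{Main Results}\label{SecMain}

We place the critical point at the origin of an interval $[P,Q]$, $P<0<Q$. An affine change of coordinates gives the normalization of \cite{B1}.

\begin{Definition}[The class $\cl$]
Let $\cl$ be the set of $C^3$ maps $f:[P,Q]\setminus\{0\}\to[P,Q]$ such that
\begin{enumerate}
\item $f'>0$, and the critical values satisfy $f(0_+)<0<f(0_-)$;
\item $P$ and $Q$ are fixed points, with $f'(P)>1$ and $f'(Q)>1$;
\item $Sf=f'''/f'-\frac32(f''/f')^2<0$;
\item $f$ is \emph{non-flat}: there are exponents $\alpha,\beta>1$ and $C^3$ diffeomorphisms $\phi_-$, $\phi_+$, defined on $[P,0]$, $[0,Q]$ and vanishing at $0$, such that
$$f(x)=\begin{cases}f(0_-)-|\phi_-(x)|^\alpha&\text{if }x<0,\\ f(0_+)+|\phi_+(x)|^\beta&\text{if }x>0.\end{cases}$$
\end{enumerate}
\end{Definition}

We use the terminology of \cite{B1,B2}. A \emph{periodic attractor} is a periodic orbit that attracts from at least one side, or a \emph{super-attractor}, that is, an orbit of $0_-$ or $0_+$ that returns to $0$. A \emph{wandering interval} is a non-trivial interval whose iterates avoid $0$, are pairwise disjoint and do not tend to a periodic attractor.

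A \emph{renormalization interval} is an interval $(p,q)\ne(P,Q)$ around $0$ whose first return map has just two branches, defined on $(p,0)$ and $(0,q)$, which fix $p$ and $q$. The map is \emph{$\infty$-renormalizable} if it has infinitely many such intervals, and an attractor trapped by all of them is \emph{solenoidal}. A \emph{Cherry map} is one whose first return to some neighborhood of $0$ is conjugate to an injective circle map with irrational rotation number. A Cherry map has no periodic points near $0$.

A compact invariant set is \emph{transitive} if it is the $\omega$-limit set of one of its points. It is \emph{chaotic} if it is transitive, has dense periodic points and positive topological entropy, and has a dense subset on which the Lyapunov exponents exceed a positive constant. A transitive attractor is \emph{wild} if it lies in a strictly larger transitive set.

\begin{Theorem}[Brand\~ao {\cite[Theorem C]{B1}, \cite[Theorem D and Lemma 3.6]{B2}}]\label{ThBrandao}
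If $f\in\cl$ has no periodic attractor, there is a compact set $\Lambda$, the topological attractor, with $\omega_f(x)=\Lambda$ for a residual set of points $x$. It is a Cherry attractor, a solenoidal attractor, a chaotic cycle of intervals, a chaotic Cantor set or a wild Cantor attractor. The last two cases require a wandering interval. If there is a wandering interval, the union of all wandering intervals is dense.
\end{Theorem}

All points of a wandering interval $J$ have the same $\omega$-limit set $\omega_f(J)$, so $\Lambda=\omega_f(J)$. In the absence of periodic attractors, $\omega_f(x)$ is also constant almost everywhere \cite{StP}, \cite[Theorem B]{BPP}. Thus, for the maps below, $\Lambda$ is the metrical attractor too.

\begin{Definition}
Let $\cw$ be the set of $f\in\cl$ that have a wandering interval, have no periodic attractor, and have periodic points accumulating on both sides of $0$. We say that $f\in\cw$ belongs to
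\begin{enumerate}
\item $\cw_{Sol}$, if $f$ is $\infty$-renormalizable and $\Lambda$ is a solenoidal attractor;
\item $\cw_{Cha}$, if $\Lambda$ is a chaotic Cantor set;
\item $\cw_{Wild}$, if $\Lambda$ is a transitive Cantor set without periodic points, strictly contained in a chaotic Cantor set.
\end{enumerate}
\end{Definition}

No map in $\cw$ is a Cherry map.

Call $f\in\cl$ \emph{full} if $f(0_-)=Q$ and $f(0_+)=P$. Compose its left branch with the affine map that fixes $P$ and sends $Q$ to $a$, and its right branch with the affine map that fixes $Q$ and sends $P$ to $b$. This gives a map $f_{a,b}$ with critical values $a$ and $b$. The basic example, on $[-1,1]$, is
\begin{equation}\label{EqStandard}
f_{a,b}(x)=\begin{cases}a-(1+a)|x|^\alpha&\text{if }x<0,\\ b+(1-b)x^\beta&\text{if }x>0.\end{cases}
\end{equation}

\begin{maintheorem}\label{ThA}
Let $f\in\cl$ be a full map, with any exponents $\alpha,\beta>1$. For each of the classes $\cw_{Sol}$, $\cw_{Cha}$ and $\cw_{Wild}$, every neighborhood of $(Q,P)$ contains uncountably many $(a,b)$ such that $f_{a,b}$ belongs to that class. For the last two classes, these maps can be chosen non-renormalizable.
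\end{maintheorem}

Cherry attractors and cycles of intervals are classical. Applying Theorem~\ref{ThA} to \eqref{EqStandard} with $\alpha=\beta$, we get the following.

\begin{maincorollary}
The Martens--de Melo conjecture on wandering intervals fails for every exponent bigger than one, in particular for maps with two quadratic branches. Each of the five types of attractor in Theorem~\ref{ThBrandao} occurs.
\end{maincorollary}

The examples are not confined to a neighborhood of the full maps. A map is \emph{Misiurewicz} if it has no periodic attractor and the orbits of its critical values avoid a neighborhood of $0$. Such a map is neither Cherry nor $\infty$-renormalizable.

\begin{maintheorem}\label{ThC}
Suppose that $f\in\cl$ has no periodic attractor and is neither a Cherry map nor $\infty$-renormalizable. Then each of $\cw_{Sol}$, $\cw_{Cha}$ and $\cw_{Wild}$ contains maps $g$, with the exponents of $f$, for which $\|g-f\|_{C^1}$ is arbitrarily small. If $f$ is Misiurewicz, $g-f$ can be taken $C^\infty$ on each side of $0$ and arbitrarily small in any given $C^r$ norm.
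\end{maintheorem}

We do not know whether the first assertion holds for every $\infty$-renormalizable map, or whether the second holds without the Misiurewicz condition.

\subsubsection*{Related works on wandering intervals}

Berry and Mestel \cite{BM} proved that for Lorenz maps of bounded nonlinearity, wandering intervals occur only in the Cherry case. For contracting maps, they were excluded by Martens and Winckler \cite{MW} for certain $\infty$-renormalizable combinatorics, and under growth conditions on the derivatives along the critical orbits; see Cui and Ding \cite{CD} and Ji \cite{Ji}. St.~Pierre \cite{StP} showed that a wandering interval must accumulate on both sides of the critical point. Olivares-Vinales and Shen \cite{OS} excluded wandering intervals for asymmetric unimodal maps. The conjecture is recorded as open in \cite{B2} and by Pinheiro \cite{Pi}. The wild attractors of Bruin, Keller, Nowicki and van Strien \cite{BKNS} are metrical attractors only, whereas those of $\cw_{Wild}$ are also topological.

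Obtaining a wandering set from an infinite sequence of perturbations is a known strategy. It was used by Hall \cite{Ha} for circle maps with flat critical points, by Colli and Vargas \cite{CV} and Kiriki and Soma \cite{KS} near homoclinic tangencies, and by Benedetto \cite{Be} for $p$-adic polynomials. The last three also balance a contraction against long passages near a saddle or a repeller. The use of monotonicity in the parameters of a Lorenz family comes from \cite{MM}. The new ingredient here is Proposition~\ref{PropKey}.

\section{Some Useful Results on Itineraries and Schwarzian Derivative}

Let $f\in\cl$ and let $w$ be a word of length $|w|$ in the letters $L,R$. A point $x$ \emph{follows} $w$ if $x,f(x),\dots,f^{|w|-1}(x)$ are non-zero and lie on the sides of $0$ prescribed by $w$. If moreover $f^{|w|}(x)=z$, we say that $x$ \emph{lands on $z$ along $w$}, and that $z$ is \emph{reached} from $x$.

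The points that follow $w$ form an interval, the \emph{cylinder} of $w$. On it $f^{|w|}$ is an increasing diffeomorphism, with negative Schwarzian derivative if $w$ is not empty. We say that $0_+$ follows $Ru$ if $f(0_+)$ follows $u$, and that $0_-$ follows $Lu$ if $f(0_-)$ follows $u$. If $0_+$ and $r$ follow $w$, then so does every point of $(0,r]$. The \emph{itinerary} of a point whose orbit avoids $0$ is the infinite word that it follows.

\begin{Proposition}[Minimum Principle, see \cite{MS}]
If $g'>0$ and $Sg<0$ on $[x,y]$, then $g'>\min\{g'(x),g'(y)\}$ on $(x,y)$.
\end{Proposition}

In particular $f(x)>x$ on $(P,0)$. Otherwise $f'$ would take a value $\le1$ between $P$ and a point where $f'>1$. Likewise $f(x)<x$ on $(0,Q)$.

\begin{Lemma}\label{LemFixed}
Suppose that $0_+$ and $r$ follow $w$, and that $G=f^{|w|}$ satisfies $G(0_+)\le0$ and $G(r)>r$. Then $G$ has a unique fixed point $q\in(0,r)$. Moreover $G'(q)>1$, $G(x)<x$ on $(0,q)$ and $G(x)>x$ on $(q,r]$.
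\end{Lemma}

\begin{proof}
As $G'(0_+)=0$, we have $G(x)<x$ for small $x$, so there is a fixed point. For any fixed point $q$, the mean value theorem gives points on both sides of $q$ where $G'>1$. By the Minimum Principle, $G'(q)>1$. The graph thus crosses the diagonal upwards at every fixed point, so there is only one.
\end{proof}

\begin{Lemma}\label{LemWandering}
Let $J$ be a non-trivial interval whose iterates avoid $0$. Suppose that every one-sided neighborhood of $0$ contains an iterate of $J$. Then
\begin{enumerate}
\item the iterates of $J$ have pairwise distinct itineraries;
\item no one-sided neighborhood of $0$ consists of points with periodic itinerary;
\item $f$ has no periodic attractor and $J$ is a wandering interval.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that the itinerary of $x\in J$ is eventually periodic, with period $m$. Since both branches are increasing, the sign of $f^{n+m}(x)-f^n(x)$ is the same for all large $n$. The tail of the orbit then splits into $m$ sequences that are monotone in the same direction. Such an orbit cannot accumulate on $0$ from both sides. This proves (1) and (2).

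A super-attractor would contradict (2). Let $p$ be an attracting periodic point of period $m$. Let $T$ be the cylinder of length $m$ containing $p$, and $g=f^m|_T$. As $g'(p)\le1$, the Minimum Principle gives a component $T'$ of $T\setminus\{p\}$ on which $g'<1$. Then $g(T')\subset T'$, so $T'$ has periodic itinerary. The endpoint of $T'$ other than $p$ is not $P$ or $Q$, where $g'>1$. Hence some iterate of $T'$ is a one-sided neighborhood of $0$, which contradicts (2). Finally, the iterates of $J$ are disjoint by (1).
\end{proof}

\section{The Unfolding of a Super-attractor}\label{SecUnfold}

\subsection{Traps and connections}

\begin{Definition}[Unfoldings]
An \emph{unfolding} of $f\in\cl$ is a family
$$f_\mu(x)=\begin{cases}f(x)+s\,h_-(x)&\text{if }x<0,\\ f(x)+t\,h_+(x)&\text{if }x>0,\end{cases}\qquad\mu=(s,t).$$
Here $h_-$ and $h_+$ are $C^3$ on $[P,0)$ and $(0,Q]$, with $h_-(P)=h_+(Q)=0$. Near $0$, each is an affine, possibly constant, function of $f$. We require $h_+>0$ on $(0,Q)$ and $h_+(0_+)>0$. We only use parameters for which $f_\mu\in\cl$ and both critical values lie in $(P,Q)$.
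\end{Definition}

Near $0$, each branch of $f_\mu$ is an increasing affine function of the branch of $f$. So these parameters form an open set, and the exponents do not depend on $\mu$. We usually omit $\mu$ from the notation. Three elementary facts will be used throughout.
\begin{itemize}
\item Following a word is an open condition on the point and the parameter.
\item Landing is stable. If $x\in(P,Q)$ lands on $z$ along $u$ at $\mu$, then for $(z',\mu')$ near $(z,\mu)$ a point near $x$, continuous in $(z',\mu')$, lands on $z'$ along $u$ at $\mu'$.
\item If $x$, possibly $0_\pm$, follows $w$, then $f^{|w|}_\mu(x)$ is $C^1$ in $\mu$ and $\partial_tf_\mu^{|w|}(x)\ge0$. The inequality is strict if $w$ begins with $R$ and $x\neq Q$.
\end{itemize}

\begin{Definition}[Traps and short intervals]
A \emph{trap} is a pair $(w,r)$ such that $0_+$ and $r$ follow $w$, and $G=f^{|w|}$ satisfies $G(0_+)=0$ and $G(r)>r$. Let $q$ be the fixed point given by Lemma~\ref{LemFixed}. A non-trivial interval $[x,y]\subset(0,q)$ is \emph{short} if $G(y)<x$.
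\end{Definition}

Every point of $(0,q)$ lies in a short interval. For nearby parameters, $G$ denotes the same branch on $[0,r]$, with $G(0)=G(0_+)$, and $q$ denotes the continuation of the fixed point. Negative powers of $G$ always refer to this branch. An \emph{arc} is the graph $t=\gamma(s)$ of a continuous function on a non-trivial compact interval.

\begin{Definition}[Connections]
A parameter $\mu_*$ with a trap $(w,r)$ is a \emph{connection of type $(v,w)$} if
\begin{enumerate}
\item $0_-$ follows $v$, and $F=f^{|v|}$ satisfies $F(0_-)=q$ at $\mu_*$;
\item $\mu_*$ is an endpoint of an arc at all other points of which $G(0)=0$ and $F(0_-)>q$.
\end{enumerate}
We write $F(0)$ for $F(0_-)$.
\end{Definition}

No transversality is required, so connections can be found by the intermediate value theorem.

\begin{Lemma}\label{LemConnection}
Let $\Gamma$ be an arc at every point of which there is a trap with word $w$ and $0_-$ follows $v$. Let $e$ be a point that depends continuously on $\mu\in\Gamma$ and lands on $q$ along a fixed word $u$. If $F(0)-e$ takes both signs on $\Gamma$, then $\Gamma$ contains a connection of type $(vu,w)$, at which $F(0)=e$.
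\end{Lemma}

\begin{proof}
Take a component of $\{\mu\in\Gamma\,;\,F(0)>e\}$ and an endpoint $\mu_*$ of it where $F(0)=e$. For $\mu$ in this component and near $\mu_*$, both $e$ and $F(0)$ follow $u$. Hence $f^{|u|}(F(0))>f^{|u|}(e)=q$.
\end{proof}

\subsection{The transport of short intervals}

Near a connection, set $\eps=-G(0)$. If $\eps\ge0$, then $G$ maps $[0,q]$ onto $[-\eps,q]$, and we can define
$$z_i=G^{-i}(0),\qquad i\ge0.$$
If $\eps>0$, then $0=z_0<z_1<z_2<\cdots$ and $z_i\to q$.

\begin{Proposition}\label{PropKey}
Let $\mu_*$ be a connection of type $(v,w)$ and let $[x,y]$ be short at $\mu_*$. Given a neighborhood $N$ of $\mu_*$ and $\eta>0$, there are integers $k>j\ge1$ and an arc $\Gamma\subset N$ on which the following holds.
\begin{enumerate}
\item $0<\eps<\eta$ and $z_1<\eta$. The interval $[-\eps,0)$ follows $v$, and $F(-\eps)=z_k$.
\item $[x,y]$ follows $w^j$, and $[\wh x,\wh y]:=G^j([x,y])\subset(0,z_1)$.
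\item $F(0)\ge G^{-(k+1)}(\wh x)$. Equality holds at one endpoint of $\Gamma$, and $F(0)>q$ at the other.
\item Let $\wh w=wvw^k$, and define $\wh r\in(0,z_1)$ by $F(G(\wh r))=z_{k+1}$. Then $(\wh w,\wh r)$ is a trap, and $[\wh x,\wh y]$ is short for it.
\end{enumerate}
\end{Proposition}

\begin{proof}
Write $\mu_*=(s_*,t_*)$ and $\lambda=G'(q)$. A star denotes the value of an object at $\mu_*$. Fix
$$\xi\in(G_*(y),x)\quad\text{and}\quad d=\xi/2.$$
Let $t=\gamma(s)$ be the arc in the definition of connection. For a small closed interval $S$ with endpoints $s_*$ and $s_1$, and a small $\tau>0$, let
$$\ck=\{(s,t)\,;\,s\in S,\ \gamma(s)-\tau\le t\le\gamma(s)\}\subset N.$$
The constants implied by $\asymp$, $\lesssim$ and $O(\cdot)$ will not depend on $\mu\in\ck$ or on the indices.

As $\partial_tG(0)>0$, we have $\eps\asymp\gamma(s)-t$. We take $\ck$ so small that on it Lemma~\ref{LemFixed} applies to $(w,r)$, that $0_-$ and $[-\eps,0)$ follow $v$, and that $\eps<\eta$, $z_1<\eta$, $y<q$ and $F(-\eps)>d$. Note that
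\begin{equation}\label{EqQ}
\partial_tq=-\frac{(\partial_tG)(q)}{\lambda-1}<0 .
\end{equation}

Each of $G$ and $F$ is a non-flat branch of $f_\mu$ followed by a diffeomorphism with uniform $C^2$ bounds. Therefore
\begin{gather}
G(\zeta)+\eps\asymp\zeta^\beta\quad\text{for }0<\zeta\le q,\label{EqG}\\
F(0)-F(-\eps)\asymp\eps^\alpha,\qquad F'\lesssim\eps^{\alpha-1}\text{ on }[-\eps,0).\label{EqF}
\end{gather}
Also, $\zeta G'(\zeta)/(G(\zeta)+\eps)\to\beta$ uniformly as $\zeta\to0$. So there are $\sigma>0$ and $\beta'>1$ such that
\begin{equation}\label{EqRatio}
\frac{G(\zeta')}{G(\zeta)}\ge\frac{G(\zeta')+\eps}{G(\zeta)+\eps}\ge\Big(\frac{\zeta'}{\zeta}\Big)^{\beta'}\quad\text{if }0<\zeta<\zeta'\le\sigma\text{ and }G(\zeta)>0.
\end{equation}
Finally, $G^{-m}(d)\to q$ exponentially fast and $\log G'$ is Lipschitz on $[d,q]$, both uniformly on $\ck$. Together with Lemma~\ref{LemFixed} and compactness, this gives
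\begin{equation}\label{EqLinear}
(G^{-m})'(\zeta)\asymp\lambda^{-m},\qquad G^{-1}(\zeta)-\zeta\asymp q-\zeta\qquad\text{for }\zeta\in[d,q),\ m\ge0.
\end{equation}

\medskip
\noindent\emph{Step 1: the arcs $F(-\eps)=z_k$.}
The function $F(-\eps)$ is strictly increasing in $t$, while $q$ and $z_k$ are non-increasing in $t$. All are continuous on $\ck$. Let $D=F(-\eps)-q$. On the top edge $t=\gamma(s)$ we have $D\ge0$, with equality only at $\mu_*$. Thus $D(s_*,t_*-\tau)<0$. Shrinking $S$, we may assume that $D<0$ on the whole bottom edge.

By Dini's theorem,
\begin{equation}\label{EqDini}
z_k\to q\text{ uniformly on compact subsets of }\ck\cap\{\eps>0\}.
\end{equation}
So for large $k$, the function $F(-\eps)-z_k$ is negative on the bottom edge. It is positive on the top edge, where $z_k=0$, and it is strictly increasing in $t$. Its zero set is therefore an arc $\Gamma^k$ over $S$, on which $\eps>0$. On $\Gamma^k$ we have $z_k>d$, so \eqref{EqF} and \eqref{EqLinear} give
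\begin{equation}\label{EqTwo}
F(0)-z_k\asymp\eps^\alpha,\qquad z_{k+1}-z_k\asymp q-z_k .
\end{equation}

\medskip
\noindent\emph{Step 2: the ends of $\Gamma^k$.}
At $s=s_1$, the function $D$ is positive on the top edge and negative on $\Gamma^k$. So at this end of $\Gamma^k$, $\eps$ is bounded below independently of $k$. By \eqref{EqDini} and \eqref{EqTwo}, $F(0)>2q-z_k$ there for large $k$.

At $s=s_*$, monotonicity gives $F(0)\le q_*$. By \eqref{EqQ},
$$q-z_k\ge q-F(0)\ge q-q_*\gtrsim t_*-t\asymp\eps .$$
With \eqref{EqDini}, this forces $\eps\to0$ as $k\to\infty$. Since $\alpha>1$, \eqref{EqTwo} now gives $F(0)<z_{k+1}$ at this end, for large $k$.

Hence $\Gamma^k$ has a subarc $\Delta^k$ on which
$$z_{k+1}\le F(0)\le 2q-z_k,$$
and each inequality is an equality at one of its endpoints. By \eqref{EqTwo},
\begin{equation}\label{EqBalance}
q-z_k\asymp\eps^\alpha\quad\text{on }\Delta^k.
\end{equation}
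By \eqref{EqDini} and \eqref{EqBalance}, both $\eps$ and $D=z_k-q$ tend to $0$ uniformly on $\Delta^k$. The only point of $\ck$ with $\eps=D=0$ is $\mu_*$. So $\Delta^k\to\{\mu_*\}$ as $k\to\infty$.

\medskip
\noindent\emph{Step 3: the size of $\eps$.}
Let $M=\log(1/\eps)$. By \eqref{EqG}, $z_{i+1}^\beta\asymp z_i+\eps$. Thus $z_1^\beta\asymp\eps$. For $i\ge1$ we have $z_i\ge z_1\gtrsim\eps$, so $z_{i+1}^\beta\asymp z_i$. Taking logarithms and summing a geometric series,
\begin{equation}\label{EqZ}
\log(1/z_i)=\beta^{-i}M+O(1),\qquad i\ge1.
\end{equation}

Let $i$ be the least index with $z_i\ge d$. By \eqref{EqZ}, the point of index $\lceil\log_\beta M\rceil$ is bounded away from $0$, and a bounded number of further steps reaches $d$. So $i=O(\log M)$. On $\Delta^k$ we have $i\le k$ and $z_i<G^{-1}(d)$. By \eqref{EqLinear}, $q-z_k\asymp\lambda^{-(k-i)}$. Comparing with \eqref{EqBalance}, we get $\alpha M=k\log\lambda+O(\log M)$. Hence
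\begin{equation}\label{EqM}
\frac Mk\to\frac{\log\lambda_*}{\alpha}\quad\text{uniformly on }\Delta^k.
\end{equation}

\medskip
\noindent\emph{Step 4: the choice of $k$.}
By \eqref{EqG} with $\eps=0$, the B\"ottcher limit $\Phi=\lim_i\beta^{-i}\log(1/G_*^i(\xi))$ exists, and
\begin{equation}\label{EqPhi}
\log(1/G_*^i(\xi))=\beta^i\Phi+O(1).
\end{equation}
Since $G_*^i(\xi)\to0$, we have $\Phi>0$. For large $j$, put
$$k=k(j)=\Big\lfloor\frac{\alpha\Phi\beta^j}{\log\lambda_*}\Big\rfloor>j.$$
From now on, limits are taken as $j\to\infty$, along an arbitrary sequence of parameters in $\Delta^{k(j)}$. So they are uniform on these arcs. By \eqref{EqM}, $\beta^{-j}M\to\Phi$.

We claim that $z_j\to\xi$. Let $\zeta$ be a limit point of $z_j$. By \eqref{EqZ}, $\zeta\in(0,q_*]$. For fixed $i$, we have $z_{j-i}=G^i(z_j)\to G_*^i(\zeta)$ along the subsequence. Then \eqref{EqZ} gives $\log(1/G^i_*(\zeta))=\beta^i\Phi+O(1)$. By \eqref{EqPhi}, $G_*^i(\zeta)\asymp G_*^i(\xi)$ for all $i$. In particular both orbits tend to $0$. If $\zeta\neq\xi$, then \eqref{EqRatio} would make their ratio tend to $0$ or $\infty$. This proves the claim.

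It follows that $z_{j+1}\to G_*^{-1}(\xi)>y$. Fix $y_1\in(y,G_*^{-1}(\xi))$. For large $j$,
\begin{equation}\label{EqOrder}
z_j<x<y<y_1<z_{j+1}.
\end{equation}
This proves (2) on $\Delta^k$.

\medskip
\noindent\emph{Step 5: the image is short.}
Fix $i_0$ with $G_*^{i_0}(y_1)<\sigma$. There is $\theta>1$ such that, for large $j$, $G^{i_0}(y_1)\le\sigma$ and $G^{i_0}(y_1)/G^{i_0}(y)\ge\theta$. By \eqref{EqOrder} and \eqref{EqRatio},
$$\frac{z_1}{\wh y}\ge\frac{G^j(y_1)}{G^j(y)}\ge\theta^{(\beta')^{j-i_0}}\to\infty .$$
So $G(\wh y)+\eps\asymp\wh y^{\,\beta}=o(z_1^\beta)=o(\eps)$. By \eqref{EqF} and \eqref{EqBalance},
$$F(G(\wh y))-z_k=F(G(\wh y))-F(-\eps)=o(\eps^\alpha)=o(q-z_k).$$
On the other hand, $x-z_j\to x-\xi>0$. By \eqref{EqLinear},
$$G^{-k}(\wh x)-z_k=G^{-(k-j)}(x)-G^{-(k-j)}(z_j)\asymp\lambda^{-(k-j)}\asymp q-z_k .$$
We can therefore fix $j$ so large that, on $\Delta^k$,
\begin{equation}\label{EqShort}
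z_k<F(G(\wh y))<G^{-k}(\wh x)<z_{k+1}.
\end{equation}

Since $z_{k+1}<G^{-(k+1)}(\wh x)<q<2q-z_k$, there is a subarc $\Gamma\subset\Delta^k$ that satisfies (3). On $\Gamma$, the map $F\circ G$ sends $(0,z_1)$ onto $(z_k,F(0))\ni z_{k+1}$. So $\wh r$ is well defined, and $\wh y<\wh r$ by \eqref{EqShort}. Both $0_+$ and $\wh r$ follow $\wh w$. The branch $\wh G=G^k\circ F\circ G$ satisfies
$$\wh G(0_+)=0,\qquad\wh G(\wh r)=z_1>\wh r,\qquad\wh G(\wh y)<\wh x .$$
Thus $(\wh w,\wh r)$ is a trap. As $\wh G(\wh y)<\wh y$, its fixed point $\wh q$ is bigger than $\wh y$. So $[\wh x,\wh y]$ is short.
\end{proof}

By (3) and the inequalities $\wh x<\wh q<q$, Lemma~\ref{LemConnection} applies on $\Gamma$ to the new trap, with
\begin{equation}\label{EqTargets}
e=G^{-m}(\wh q)\quad\text{for any }m\ge k+1.
\end{equation}
It gives a connection of type $(vw^m,\wh w)$. So the proposition can be iterated.

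\section{The Wandering Interval}\label{SecLimit}

Start with a connection $\mu_0$ of type $(v_0,w_0)$, with trap $(w_0,r_0)$, a short interval $J=J_0$ and a small compact neighborhood $N_0$ of $\mu_0$. The interval $J$ stays fixed while the parameter changes. We construct connections $\mu_n$ of type $(v_n,w_n)$, with traps $(w_n,r_n)$, and compact neighborhoods $N_n$ of $\mu_n$. We write $F_n$, $G_n$ and $q_n$ for the corresponding branches and fixed points. At each stage an iterate $J_n$ of $J$ is short at $\mu_n$.

Given stage $n$, apply Proposition~\ref{PropKey} to $\mu_n$ and $J_n$, with $\eta=1/(n+1)$ and with $N$ inside the interior of $N_n$. This gives $k_n>j_n\geq 1$ and an arc $\Gamma_n$. Put
\begin{equation}\label{EqWords}
w_{n+1}=w_nv_nw_n^{k_n},\qquad u_{n+1}=w_0^{j_0}w_1^{j_1}\cdots w_n^{j_n},\qquad J_{n+1}=f^{|u_{n+1}|}(J).
\end{equation}
Choose a connection $\mu_{n+1}\in\Gamma_n$ of some type $(v_{n+1},w_{n+1})$. Let $r_{n+1}$ be the value of $\wh r$ at $\mu_{n+1}$, so that $r_{n+1}<\min\{r_n,1/(n+1)\}$. The following open conditions hold at $\mu_{n+1}$.
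\begin{enumerate}
\item[(a)] $0_+$ and $r_{n+1}$ follow $w_{n+1}$, and $0_-$ follows $v_{n+1}$. Also $G_{n+1}(r_{n+1})>r_{n+1}$, and $q_{n+1}$ is defined and lies in $(0,r_{n+1})$.
\item[(b)] $J$ follows $u_{n+1}$, and $J_{n+1}\subset(0,r_{n+1})$.
\item[(c)] $-1/(n+1)<G_n(0)<G_n(r_{n+1})<0$.
\end{enumerate}
Let $N_{n+1}\subset N_n$ be a compact neighborhood of $\mu_{n+1}$, of diameter less than $1/(n+1)$, on which they hold. We may also require on $N_{n+1}$ finitely many other open conditions that hold at $\mu_{n+1}$. Note that (c) implies $r_{n+1}<q_n$.

The sets $N_n$ shrink to a single point $\mu_\infty$, which we call a \emph{limit parameter}.

\begin{Proposition}\label{PropLimit}
At a limit parameter, $f\in\cw$ and $J$ is a wandering interval. The set $\Lambda=\omega_f(J)$ is a transitive Cantor set, equal to the closure of the orbit of $f(0_+)$. If the itinerary of a point $x$ contains every $w_n$, then $\omega_f(x)\supset\Lambda$.
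\end{Proposition}

\begin{proof}
By (b), the iterates of $J$ avoid $0$. By (b) and (c), $J_{n+1}$ tends to $0$ from the right and $G_n(J_{n+1})$ tends to $0$ from the left. The same is true of the periodic points $q_{n+1}$ and $G_n(q_{n+1})$. Lemma~\ref{LemWandering} shows that $J$ is wandering and $f\in\cw$.

Since $k_n\ge j_n+1$, induction on \eqref{EqWords} shows that $u_n$ is a suffix of $w_n$. Let $I$ be an open interval that meets $\Lambda$. The lengths of the iterates of $J$ tend to $0$, so $I$ contains three of them. Their itineraries are distinct, so some word $u$ is followed by the middle one and by neither of the others. The cylinder of $u$ lies in $I$. Now $u$ occurs in some $u_n$, hence in $w_n$, hence at least $2^m$ times in $w_{n+m}$. So an orbit whose itinerary contains every $w_n$ visits $I$ infinitely often. This proves the last assertion.

That assertion applies to $b=f(0_+)$, whose orbit avoids $0$ by (a). As $J_n$ tends to $0$ from the right, the orbit of $b$ lies in $\Lambda$. Thus $\Lambda=\omega_f(b)$ is the closure of this orbit, and it is transitive.

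An isolated point of $\Lambda$ would be visited twice by the orbit of $b$. Then $\Lambda$ would be a periodic orbit, which is impossible as $0\in\Lambda$. An open interval inside $\Lambda$ would contain an iterate of $J$, but the interior of such an iterate is disjoint from $\omega_f(J)$. So $\Lambda$ is a Cantor set.
\end{proof}

\section{Topological Attractors}\label{SecAttractors}

The type of $\Lambda$ depends on how $\mu_{n+1}$ is chosen in $\Gamma_n$. We describe three rules.

\subsection{The solenoidal attractor}

\begin{Proposition}\label{PropSol}
Choose every $\mu_{n+1}$ by \eqref{EqTargets} with $m=k_n+1$. If the neighborhoods $N_n$ are small enough, the limit map belongs to $\cw_{Sol}$.
\end{Proposition}

\begin{proof}
Here $v_{n+1}=v_nw_n^{k_n+1}$ is a cyclic permutation of $w_{n+1}$. So $p_{n+1}=G_n(q_{n+1})<0$ follows $v_{n+1}$ and is fixed by $F_{n+1}$. For $n\ge1$ we have $G_n(0)=0>p_n$ at $\mu_n$, and $0<F_n(0)<q_n$ at $\mu_{n+1}$. We require $G_n(0)>p_n$ on $N_n$, and $0<F_n(0)<q_n$ on $N_{n+1}$.

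Consider the limit map, fix $n\ge1$ and drop the index. With $m=|v|=|w|$, we have
$$f^m((p,0))\subset(p,q)\supset f^m((0,q)).$$
We check that $m$ is the first return time to $(p,q)$. Let $0<i<m$. The interval $f^i([p,0))$ lies on one side of $0$. If $f^i(p)\in[p,0)$, then $f^i$ maps $[p,0)$ into itself, which contradicts Lemma~\ref{LemWandering}(2). Likewise $f^i(q)\notin(0,q]$. As $p$ and $q$ lie on the same orbit, this orbit avoids $(p,q)$.

Suppose that $f^i((p,0))$ meets $(p,q)$. Its left endpoint is not in $[p,q)$, so $p=f^i(x)$ for some $x\in(p,0)$. Then $f^m(x)\in(p,q)$ lies on the orbit of $p$, a contradiction. The same argument applies to $(0,q)$.

So every $(p_n,q_n)$, $n\ge1$, is a renormalization interval. These intervals shrink to $0$ and the orbit of $J$ enters each of them. Thus $f$ is $\infty$-renormalizable and $\Lambda$ is solenoidal.
\end{proof}

\subsection{Loops and a chaotic set}

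Let $U_n$ be the set of points reached from $(q_n,r_n)$, including that interval. It is open and forward invariant. Suppose that $G_n(0)\le0$. Then the iterates of $G_n^{-1}$ contract $[q_n,r_n]$ to $q_n$, so every point of $U_n$ is reached from every right neighborhood of $q_n$.

A \emph{loop of level $n$} is a word along which some point of $(q_n,r_n)$ lands on $q_n$. Since landing is stable, having a given loop is an open condition. So is the relation $q_i\in U_n$.

\begin{Lemma}\label{LemLoop}
Let $\mu_{n+1}\in\Gamma_n$. If $F_n(0)>G_n^{-(k_n+1)}(q_{n+1})$ at $\mu_{n+1}$, then $w_{n+1}w_{n+1}w_n$ is a loop of level $n+1$. If $F_n(0)>q_n$, then also $q_n\in U_{n+1}$.
\end{Lemma}

\begin{proof}
Use the notation of Proposition~\ref{PropKey}. The branch $\wh G$ maps $(\wh q,\wh r)$ onto $(\wh q,z_1)$, and $F\circ G$ maps this interval onto $(G^{-k}(\wh q),F(0))$. Under the first hypothesis the last interval contains $G^{-(k+1)}(\wh q)$. So $\wh w\,wv\,w^{k+1}=\wh w\wh ww$ is a loop. Under the second it also contains $q$.
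\end{proof}

In particular, one application of Proposition~\ref{PropKey} and of \eqref{EqTargets} with $m=k+2$ shows that every connection is a limit of connections with a loop. For the rest of this section we assume that $\mu_0$ has a loop of level $0$, which persists on $N_0$.

\begin{Lemma}\label{LemExcursion}
Let $\ell_n$ be a loop of level $n$ at $\mu_n$. If the neighborhood $N$ used at stage $n$ is small enough, then for some $m\ge1$ the arc $\Gamma_n$ contains a connection $\mu_{n+1}$ with
\begin{equation}\label{EqV}
v_{n+1}=v_n\,w_n^m\,\ell_n\,w_n^m\qquad\text{and}\qquad F_n(0)>q_n .
\end{equation}
\end{Lemma}

\begin{proof}
Drop the index. For small $N$ and $\delta>0$ there is a continuous function $\rho(z,\mu)\in(q,r)$, defined for $\mu\in N$ and $|z-q|\le\delta$, such that $\rho(z,\mu)$ lands on $z$ along $\ell$. For large $m$, the point
$$e=G^{-m}\big(\rho(G^{-m}(\wh q),\mu)\big)$$
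is defined on all of $\Gamma$, is bigger than $q$, and is uniformly close to $q$. It lands on $\wh q$ along $w^m\ell w^m$. By Proposition~\ref{PropKey}(3), $F(0)-e$ takes both signs. Now apply Lemma~\ref{LemConnection}.
\end{proof}

From now on every $\mu_{n+1}$ is chosen by Lemma~\ref{LemExcursion}. By Lemma~\ref{LemLoop} it has a loop, so the process continues, and we may require $q_n\in U_{n+1}$ on $N_{n+1}$. We are still free to choose the loops $\ell_n$. Let
$$U=U_0\qquad\text{and}\qquad H=\{x\in U\,;\,x\text{ lands on }q_0\}.$$

\begin{Lemma}\label{LemU}
At $\mu_n$ we have $U_i=U\supset(0,q_0]$ for all $i\le n$. At $\mu_\infty$ this holds for all $i$, and $0\in U$. At any of these parameters, if $z\in U$ and an open interval $I$ meets $H$, then points of $I\cap U$ land on $z$ along arbitrarily long words.
\end{Lemma}

\begin{proof}
From $q_i\in U_{i+1}$ we get $U_i\subset U_{i+1}$. Since $q_0\in U$, the set $U$ contains a left neighborhood of $q_0$. Iterating $G_0$, we see that it contains $(G_0(0),q_0]$. This interval contains $(q_i,r_i)$ for $i\ge1$, so $U_i\subset U$. At $\mu_\infty$ it also contains $0$.

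For the last assertion, an iterate maps a subinterval of $I\cap U$ diffeomorphically onto a neighborhood of $q_0$. The point $z$ is reached from there after as many iterates of $G_0$ as we wish.
\end{proof}

\begin{Proposition}\label{PropX}
At $\mu_\infty$, the set $X=\overline H$ is a chaotic Cantor set that contains $\Lambda$.
\end{Proposition}

\begin{proof}
The set $H$ is forward invariant. As $q_0\in U_n=U$, it meets every $(q_n,r_n)$, so it accumulates on $0$ from the right. Hence $X$ contains the orbit of $f(0_+)$, and $X\supset\Lambda$.

Let $I'$ be an open interval that meets $X$, and let $m\ge1$. By Lemma~\ref{LemU} with $z\in H\cap I'$, the points of $X$ that land in $I'$ after more than $m$ steps form an open and dense subset of $X$. By Baire's theorem, $X$ is transitive. Every point of $H$ has Lyapunov exponent $|w_0|^{-1}\log G_0'(q_0)>0$.

Let $h\in H$ and let $I\subset U$ be a small closed interval centered at $h$. Some iterate maps a subinterval of $(q_0,r_0)$ diffeomorphically onto $I$. Another maps $I$ diffeomorphically onto a neighborhood of $q_0$, sending $h$ to $q_0$. Pull the first interval back by $G_0^m$, and then into $I$. For large $m$ we obtain inverse branches $g_m:I\to I_m\subset I$ of iterates of $f$, where $h\notin I_m$ and $I_m\to\{h\}$. They map $H\cap I$ into $H$.

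Since $g_m(h)\to h$, the set $X$ is perfect. For fixed $m$, the sequence $g_m^i(h)$ is monotone. Its limit is a periodic point in $X\cap I$, so periodic points are dense in $X$.

Take $m,m'$ with $I_m\cap I_{m'}=\emptyset$. Then $g_m\circ g_{m'}$ and $g_{m'}\circ g_m$ are inverse branches of the same iterate $f^T$, with disjoint images. The $2^i$ images of $h$ under their $i$-fold compositions lie in $X$. They are $(iT,\delta)$-separated for a fixed $\delta>0$. So the entropy of $X$ is at least $T^{-1}\log2$.

Finally, $X$ misses the interior of every wandering interval, since periodic points are dense in $X$. By Theorem~\ref{ThBrandao}, $X$ has empty interior.
\end{proof}

\subsection{The chaotic Cantor attractor}

\begin{Proposition}\label{PropCha}
The loops can be chosen so that $\Lambda=X$. The limit map then belongs to $\cw_{Cha}$.
\end{Proposition}

\begin{proof}
At $\mu_n$, list the words of length at most $n$ that are followed by points of $H$. We build a loop $\ell_n$ that contains all of them. Start with $z=q_n\in U$. Given $z\in U$ and a word $u$ of the list, Lemma~\ref{LemU} gives a point of $U$ that lands on $z$ along a word beginning with $u$. Replace $z$ by this point and go on to the next word. The last point obtained lies in $U=U_n$, so it is reached from $(q_n,r_n)$. Concatenating these orbit segments gives $\ell_n$.

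Now let $h\in H$ at $\mu_\infty$, and let $u$ be any word followed by $h$. Since landing is stable and $\mu_n\to\mu_\infty$, the word $u$ is in the list at $\mu_n$ for all large $n$. By \eqref{EqV} and \eqref{EqWords}, it occurs in $w_{n+2}$ for all large $n$. So the orbit of $J$ visits the cylinder of $u$ infinitely often.

Points that land on $0$ accumulate on $q_0$ from the right, because $0\in U$. They do so from the left too, because $G_0^{-m}(0)\to q_0$. So they accumulate on both sides of $h$, and the cylinders containing $h$ shrink to $h$. Thus $h\in\Lambda$. This gives $X\subset\Lambda$, and Proposition~\ref{PropX} gives the reverse inclusion.
\end{proof}

\subsection{The wild Cantor attractor}

\begin{Proposition}\label{PropWild}
Take any loop $\ell_0$, and take $\ell_n=w_nw_nw_{n-1}$ for $n\ge1$. The limit map then belongs to $\cw_{Wild}$.
\end{Proposition}

\begin{proof}
These words are loops by Lemma~\ref{LemLoop}. Fix $n\ge1$. By \eqref{EqWords}, \eqref{EqV} and induction, all $v_i$ and $w_i$ with $i\ge n$ are concatenations of $v_n$, $w_n$ and $w_{n-1}$. Each of these three words contains $w_{n-1}$. So $w_{n-1}$ occurs with bounded gaps in the itinerary of $f(0_+)$.

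Let $x\in\Lambda$ be a point whose orbit avoids $0$. The orbit of $f(0_+)$ is dense in $\Lambda$, so every word followed by $x$ occurs in the itinerary of $f(0_+)$. Hence the itinerary of $x$ contains every $w_n$. By Proposition~\ref{PropLimit}, $\omega_f(x)$ contains the Cantor set $\Lambda$, so $x$ is not periodic. Thus $\Lambda$ has no periodic points, and $\Lambda\subsetneq X$.
\end{proof}

\begin{Theorem}\label{ThConnection}
In any unfolding, every neighborhood of a connection contains uncountably many parameters in each of the classes $\cw_{Sol}$, $\cw_{Cha}$ and $\cw_{Wild}$.
\end{Theorem}

\begin{proof}
Existence follows from Propositions~\ref{PropSol}, \ref{PropCha} and \ref{PropWild}. At each stage $\mu_{n+1}\ne\mu_n$, because $G_n(0)<0$ on $\Gamma_n$. Repeating the stage with a smaller $N$ gives a second choice of $\mu_{n+1}$, and the two choices can be given disjoint neighborhoods $N_{n+1}$. Distinct sequences of choices then give distinct limit parameters.
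\end{proof}

\section{Proof of Theorems \ref{ThA} and \ref{ThC}}

By Theorem~\ref{ThConnection}, it remains to find connections.

\begin{proof}[Proof of Theorem~\ref{ThA}]
The family $f_{a,b}$ is the unfolding with $h_-=f-P$ and $h_+=Q-f$, where $a=Q+s(Q-P)$ and $b=P+t(Q-P)$. Denote its branches by $f_L$ and $f_R$. Fix a rectangle $[a_0,Q]\times[P,b_0]$, as small as we wish, on which $f_{a,b}\in\cl$ and $f_R(a)>Q/2$.

For large $m$, consider the arc $b=f_L^{-m}(0)$, $a\in[a_0,Q]$. It lies in the rectangle, since $f_L^{-m}(0)\to P$ uniformly. Along it, $0_+$ follows $w=RL^m$ and $G(0_+)=0$. Let
$$\rho=f_R^{-1}\big(f_L^{-(m-1)}(0)\big).$$
The interval $(0,\rho)$ follows $w$, and $G(\rho_-)=a$. As $m\to\infty$, $\rho\to0$ uniformly. Fix $m$ so that $\rho<Q/2<a$. Then any $r<\rho$ close to $\rho$ gives a trap $(w,r)$ with $G(r)>\rho$.

The point $e=f_R^{-n}(q)<Q$ is continuous in $a\in[a_0,Q]$ and tends to $Q$ as $n\to\infty$. For large $n$, the function $a-e$ is negative at $a=a_0$ and positive for $a$ close to $Q$. Lemma~\ref{LemConnection}, with $v=L$ and $u=R^n$, gives a connection $\mu_0$. Theorem~\ref{ThConnection} now proves the first assertion.

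For the second, note that near $\mu_0$ the set $U_0$ contains $(q,\rho)$, and hence its image $(q,a)$. This interval contains $f_R^{-1}(q)$, because $q<f_R(a)$. So $\mu_0$ has a loop, and the constructions of Propositions~\ref{PropCha} and \ref{PropWild} can start at $\mu_0$ itself. At the limit parameter, Lemma~\ref{LemU} gives $U\supset[0,a)$. Applying $f_R$, we get $U\supset(b,a)$.

Every periodic orbit other than $P$ and $Q$ lies in $(b,a)$. Indeed, its largest point is the image of a negative point, and its smallest is the image of a positive one. So a renormalization interval $V$ would have an endpoint $p\in U$. For large $n$ we have $(q_n,r_n)\subset V$ and $U=U_n$, so some $x\in V$ lands on $p$. But $x$ returns to $V$ infinitely often, while the orbit of $p$ avoids $V$. This contradiction shows that the map is non-renormalizable.
\end{proof}

An open interval $V\ni0$ is \emph{nice} if the orbits of its endpoints avoid $V$. Its \emph{return domains} are the components of the domain of the first return map to $V$. For $f\in\cl$ without periodic attractors, we use the following facts from \cite{B2}.
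\begin{enumerate}
\item[(F1)] Every interval $(p,0)$ or $(0,q)$ is mapped homeomorphically by some iterate onto a neighborhood of $0$ (Lemmas 3.1 and 3.2).
\item[(F2)] If $f$ is not a Cherry map, periodic points accumulate on both sides of $0$ (Section 2 and Lemma 4.6).
\item[(F3)] The return domains of a nice interval $V$ are dense in $V$. Those that are not adjacent to $0$ are mapped onto $V$. None is adjacent to a non-periodic endpoint of $V$ (Lemmas 3.4 and 4.1, Corollary 4.2).
\end{enumerate}
The next lemma adapts an argument on $\alpha$-limit sets from \cite[Section 6]{B1}.

\begin{Lemma}\label{LemNice}
A map $f$ as in Theorem~\ref{ThC} has arbitrarily small nice intervals with non-periodic endpoints.
\end{Lemma}

\begin{proof}
By (F2), we can choose a periodic point on each side of $0$ so that the interval between them contains none of the finitely many renormalization intervals. Let $O$ be the union of their orbits, and let $E$ be the set of points that land on $O$. Put $p=\sup E\cap[P,0)$ and $q=\inf E\cap(0,Q]$. We claim that $p=q=0$.

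Suppose that $p<0$; the case $q>0$ is symmetric. The iterates of $(p,0)$ miss $E$, so (F1) gives $q>0$. Let $l\ge1$ be the first time at which $f^l((p,0))$ meets $(p,q)$. This open interval misses $\overline E$, so it lies in $(p,q)$. The earlier iterates stay outside $(p,q)$, so $p$ follows the same word of length $l$ as $(p,0)$. Thus $f^l(p)\in\overline E\cap[p,q)=\{p\}$. The same holds on the right side. So $(p,q)$ is a renormalization interval, contrary to the choice of $O$. This proves the claim.

The points that land on $O$ in at most $n$ steps form a finite forward invariant set. The component of its complement that contains $0$ is nice. By the claim it shrinks to $0$ as $n\to\infty$. For large $n$ its endpoints lie in $E\setminus O$, so they are not periodic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThC}]
Let $V$ be a small interval given by Lemma~\ref{LemNice}. By (F3), there are return domains $I_-$ and $I_+$, to the left and right of $0$, with closures in $V\setminus\{0\}$. They are mapped onto $V$ along words $v$ and $w$. Changing $f$ inside $V$ does not affect the orbits of $f(I_\pm)$ until they arrive in $V$.

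Let $x_+\in I_+$ land on $0$ along $w$. By Lemma~\ref{LemFlatten} of the Appendix, we can change the right branch inside $V$ to obtain a map $g_0$ with $g_0(0_+)=f(x_+)$. For $g_0$, the point $0_+$ follows $w$ and $G(0_+)=0$. For $x\in I_+$ with $x>x_+$, let $r>0$ be given by $g_0(r)=f(x)$. As $x\to\sup I_+$, the point $r$ stays away from $\sup V$, while $G(r)=f^{|w|}(x)\to\sup V$. So we get a trap $(w,r)$, with fixed point $q\in V$.

Let $x_-\in I_-$ land on $q$ along $v$ under $f$. Change the left branch inside $V$ in the same way, so that $g_0(0_-)=f(x_-)$. This does not affect the trap, and now $F(0_-)=q$. If $V$ is small, then $g_0\in\cl$. It is $C^1$ close to $f$, because $0<g_0'\le f'$ on $V$ and $f'(0_\pm)=0$.

Unfold $g_0$ with $C^\infty$ functions $h_\pm$ equal to $1$ near $0$, where $h_-$ is supported in $V$. Along $t=0$, both $G$ and $q$ are independent of $s$, while $F(0_-)$ is strictly increasing in $s$. So $(0,0)$ is a connection. Theorem~\ref{ThConnection} gives the first assertion.

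If $f$ is Misiurewicz, fix $V$ so that $\overline V$ misses the orbits of the critical values. Then no return domain is adjacent to $0$. By (F3), $I_\pm$ can be taken arbitrarily close to $0$, so that $f(x_\pm)-f(0_\pm)$ is arbitrarily small. In place of Lemma~\ref{LemFlatten}, add to each branch $f(x_\pm)-f(0_\pm)$ times a fixed $C^\infty$ function supported in $V$ and equal to $1$ near $0$. The resulting map $g_0$ lies in $\cl$, and $g_0-f$ is as small as we wish in any given $C^r$ norm. The rest of the argument is unchanged.
\end{proof}

\section{Appendix}

\begin{Lemma}[Flattening a branch]\label{LemFlatten}
Let $f\in\cl$ and $0<x_0<r<Q$. There is a $C^3$ function $g$ on $(0,Q]$ such that
$$g=f\text{ on }[r,Q],\qquad 0<g'\le f',\qquad Sg<0,\qquad g(0_+)=f(x_0),$$
and $g$ is an increasing affine function of $f$ near $0$. The symmetric statement holds for the left branch.
\end{Lemma}

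\begin{proof}
Let $\psi=(f')^{-1/2}$. Then $Sf=-2\psi''/\psi$, so $\psi''>0$. By non-flatness, $x\psi'(x)/\psi(x)\to-(\beta-1)/2$ as $x\downarrow0$. Choose $x_1>0$ so small that $\psi'(x_1)<0$ and $x_1+\psi(x_1)/|\psi'(x_1)|<r$. There is a continuous function $\kappa$ on $[x_1,r]$, positive on $[x_1,r)$, with
$$\kappa(x_1)=\psi''(x_1),\quad\kappa(r)=0,\quad\int_{x_1}^r\kappa=|\psi'(x_1)|,\quad\int_{x_1}^r(y-x_1)\kappa(y)\,dy=\psi(x_1).$$
Indeed, the last two conditions only prescribe a positive mass and a barycenter in $(x_1,r)$.

Define $\chi=\psi$ on $(0,x_1]$, $\chi(x)=\int_x^r(y-x)\kappa(y)\,dy$ on $[x_1,r]$, and $\chi=0$ on $[r,Q]$. This function is $C^2$, convex, and positive on $(0,r)$. For $A\ge0$, let
$$g_A(x)=Q-\int_x^Q(\psi+A\chi)^{-2}.$$
Then $g_A=f$ on $[r,Q]$ and $0<g_A'\le f'$. Also $Sg_A<0$, because $(\psi+A\chi)''>0$, and $g_A'=(1+A)^{-2}f'$ near $0$. By dominated convergence, $g_A(0_+)$ is continuous in $A$ and tends to $f(r)$ as $A\to\infty$. It equals $f(0_+)$ at $A=0$. So it equals $f(x_0)$ for some $A$.
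\end{proof}

\end{document}
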